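\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\sln}{\widehat{\mathfrak{sl}}_n}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Rc}{\check R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\title{RSOS models, Jantzen--Seitz modules and hard hexagons:\\
Gibbs measures from corner transfer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The corner transfer matrix method predicts that the local height
probabilities of the RSOS models of type $\sln$ are given by branching
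functions. For every rank and level, and at every temperature of the ordered
regime, we attach to each ground state an ergodic Gibbs measure with exactly
these probabilities. We also prove the predicted formula for the free energy.
At level two the probabilities are generating series of Jantzen--Seitz modules
of Hecke algebras. The case $n=3$ gives a proof of Baxter's solution of the
hard hexagon model for all activities above $z_c=(11+5\sqrt5)/2$, and of the
existence of a phase transition at $z_c$.
\end{abstract}

\section{Introduction}

Baxter's corner transfer matrix method \cite{B1,B2} expresses the distribution
of a height in a restricted solid-on-solid (RSOS) model through one-dimensional
configuration sums \cite{ABF}. These sums are branching functions of affine Lie
algebras \cite{DJMO,JMO}. For the coset $(\sln)_1\times(\sln)_1/(\sln)_2$ they
enumerate a family of partitions \cite{FOW}. Foda, Leclerc, Okado, Thibon and
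Welsh \cite{FLOTW} showed that these partitions label the Jantzen--Seitz
modules: the irreducible modules of a Hecke algebra $H_m$ at an $n$th root of
unity whose restriction to $H_{m-1}$ is irreducible.

The evaluation of the sums is rigorous, but the passage from the
two-dimensional model to the sums is not. It assumes that the normalised corner
transfer matrices have infinite-volume limits which commute and are analytic,
so that their spectrum can be read off at zero temperature. The vertex operator
approach \cite{DFJMN,JMOh,FJMMN} assumes instead that the states of a
half-infinite line can be identified with a space built from
$U_q(\sln)$-modules. Rigorous results exist for the Ising model, for the free
energy of the six-vertex model \cite{DKKMT}, and in the range of convergence of
expansions such as those of \cite{JL}. Apart from cases which reduce to the
Ising model, we know of no proof that the configuration sums of an RSOS model
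are probabilities in a Gibbs measure throughout the ordered regime.

The aim of this paper is to give such a proof for all the models of type
$\sln$ of \cite{JMO}, which include regime III of the models of \cite{ABF}.
Theorem~\ref{main} produces one ergodic Gibbs measure for each ground state,
with the predicted one-point function. It also determines the free energy, with
an error of the order of the perimeter.

The algebra that we use is that of \cite{FR,DJO,JMOh,FJMMN}. The new part is
analytic. We first show, by means of the Fock space, that for real $q$ the level
one vertex operator is a unitary map of Hilbert spaces. The half transfer
matrices are then bounded operators, and their traces define a consistent
family of weights, which are not obviously positive. Unitarity also bounds the
normalised row transfer matrix uniformly in its length, so that the weights form
a finite complex measure on each infinite strip. Finally we prove that this
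measure is ergodic, which forces it to be positive. No infinite-volume limit of
a transfer matrix is taken.

As an application, we treat the hard hexagon model, which is the level two
model of $\widehat{\mathfrak{sl}}_3$ at a special value of the spectral
parameter. We obtain Baxter's free energy and three crystalline phases with his
order parameter, for every $z>z_c$. Their densities are generating series of
Jantzen--Seitz partitions. We do not classify all Gibbs measures, and we do not
treat the fluid phase $z<z_c$.

\section{RSOS models and branching functions of $\sln$}

Fix $n\ge2$, a level $\ell\ge2$ and a real number $0<q<1$. The limit $q\to0$
is zero temperature, and $q\to1$ is the critical point. Put
\[
L=n+\ell,\quad p=q^{2L},\quad r=q^{2n},\quad
\Theta(y)=(y;p)_\infty(p/y;p)_\infty,\quad [u]=q^{u^2/L-u}\Theta(q^{2u}).
\]
Then $[-u]=-[u]$, $[L-u]=[u]$, and $[u]>0$ for $0<u<L$.

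We use the usual notation for $\sln$, with indices in $\Z/n$ and weights taken
modulo $\delta$. Let $P_\ell$ be the set of dominant weights of level $\ell$,
and let $\ep_j=\La_j-\La_{j-1}$. For $a,b\in P_\ell$ write $a\to b$ if
$b=a+\ep_j$ for some $j$. This directed graph is strongly connected. The
\emph{class} of a weight is its image in $\Z/n$ under $\La_j\mapsto j$. Each
arrow raises the class by one.

Consider a path $a\to b\to c$ with $b=a+\ep_i$ and $c=b+\ep_j$. If $i\ne j$,
let $k\in\{1,\dots,n-1\}$ be congruent to $j-i$, and put
\[
s=\sum_{m=i}^{i+k-1}\bigl(\langle h_m,a\rangle+1\bigr),\qquad 1\le s\le L-2.
\]
The other path $a\to a+\ep_j\to c$ exists if and only if $s\ge2$. It has
$(n-k,L-s)$ in place of $(k,s)$.

A \emph{configuration} assigns a height in $P_\ell$ to each site of $\Z^2$, so
that each step to the right and each step upwards is an arrow. A face with
heights $a,b,c,d$ at its SW, SE, NE and NW corners has the weight \cite{JMO}
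\begin{equation}\label{W}
W(a,b,c,d)=
\begin{cases}
[1-u] & i=j,\\
[1][s+u]/[s] & i\ne j,\ d=b,\\
[u]\sqrt{[s-1][s+1]}\,/[s] & d\ne b.
\end{cases}
\end{equation}
This is symmetric in $b$ and $d$. We assume that $0<u\le1$, and that $u<1$ if
$n=2$. The weights are then non-negative, and $\tau=2u/n$ lies in $(0,1)$.

Let $Z_{M,N}$ be the sum, over all configurations of a rectangle of $M\times N$
faces, of the product of the face weights. A \emph{Gibbs measure} is a
probability measure on configurations under which the heights inside any
rectangle, given all the other heights, have law proportional to this product.

Let $V(a)$ be the irreducible module with highest weight $a$ and highest vector
$u_a$. Let $D$ denote the principal degree, which counts lowering operators. For
$\xi\in P_{\ell-1}$ and $\eta\in P_1$, write
\begin{equation}\label{dec}
V(\xi)\otimes V(\eta)=\bigoplus_a H_a\otimes V(a),\qquad
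\chi_a(x)=\Tr_{V(a)}x^D,\qquad b^a_{\xi\eta}(x)=\Tr_{H_a}x^D .
\end{equation}
Here $H_a$ is the space of highest weight vectors of weight $a$. Up to a power
of $x$, the series $b^a_{\xi\eta}(x)$ is the usual branching function, or
configuration sum, evaluated at $x^n$.

The ground states are labelled by the pairs $(\xi,\eta)$. For $\eta=\La_j$, the
height at the site $(x_1,x_2)$ is $\xi+\La_{j+x_1+x_2}$. The prediction of
\cite{ABF,DJMO,JMO} is that, in the corresponding phase, the origin has height
$a$ with probability
\begin{equation}\label{LHP}
P_{\xi\eta}(a)=\frac{\chi_a(q^2)\,b^a_{\xi\eta}(q^2)}{\chi_\xi(q^2)\,\chi_\eta(q^2)} .
\end{equation}
To describe the free energy, put $\{y\}=\prod_{i,j\ge0}(1-p^ir^jy)$ and
\[
\varphi(y)=\frac{\{py\}\{pry\}}{\{pq^2y\}\{prq^{-2}y\}},\qquad
\Gamma(y)=\varphi(y)\frac{(ry;r)_\infty}{(q^2y;r)_\infty},
\]
\begin{equation}\label{kappa}
\kappa(u)=[1-u]\;y^{-(n-1)(L-1)/nL}\;\frac{\Gamma(1/y)}{\Gamma(y)},\qquad y=q^{2u}.
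\end{equation}
The zero of $[1-u]$ at $y=q^2$ cancels a pole of $\Gamma(1/y)$. So $\kappa$ is
holomorphic and non-zero on $0\le\re u\le1$, and positive on $[0,1]$. We write
$\widehat W=W/\kappa$.

\section{The Fock space and vertex operators of $U_q(\sln)$}

Let $U$ be $U_q(\sln)$ without the degree operator, at our real value of $q$.
It has generators $E_i$, $F_i$ and $K_i^{\pm1/2}=q^{\pm h_i/2}$. The coproduct
sends $E_i$ to $E_i\otimes K_i^{-1/2}+K_i^{1/2}\otimes E_i$, and likewise for
$F_i$. A module is \emph{unitary} if it has an inner product with $E_i^*=F_i$
and $K_i^*=K_i$. Tensor products of unitary modules are unitary.

Let $V_\zeta$ have an orthonormal basis $(v_j)_{j\in\Z/n}$, with $v_j$ of weight
$\ep_j$, and with $E_iv_{i+1}=\zeta v_i$ and $F_iv_i=\zeta^{-1}v_{i+1}$. It is
unitary for $|\zeta|=1$. We put $V=V_1$.

The Fock space $\mathcal F_j$ \cite{Hay,MM} has an orthonormal basis
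$|\lambda\rangle$ indexed by partitions. The node in row $x_1$ and column $x_2$
has colour $j+x_2-x_1$. After rescaling the usual generators by $K_i^{\pm1/2}$,
the action takes the following form. If $\mu$ is obtained from $\lambda$ by
adding an $i$-node, then
\[
\langle\mu|F_i|\lambda\rangle=\langle\lambda|E_i|\mu\rangle=q^{(N^+-N^-)/2}.
\]
Here $N^+$ (resp.\ $N^-$) is the number of addable minus the number of
removable $i$-nodes above (resp.\ below) that node. So $\mathcal F_j$ is
unitary, and so is the submodule $V(\La_j)$ generated by the empty partition.
Taking tensor products, every $V(a)$ is unitary. Since $q$ is not a root of
unity, the characters and branching functions are those of $\sln$.

We use the same symbols for modules and for their Hilbert completions. A
\emph{bounded intertwiner} is a bounded operator $T$ between completions such
that $\langle Txv,w\rangle=\langle Tv,x^*w\rangle$ for $x\in U$ and algebraic
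vectors $v,w$. For each $i$, our modules are orthogonal sums of
finite-dimensional modules over the $i$th copy of $U_q(\mathfrak{sl}_2)$, and the
condition says that $T$ is a morphism on each isotypic component. Hence it is
preserved by composition, adjoints and tensor products.

Let $V'$ be finite-dimensional. An intertwiner $V(b)\to V(a)\otimes V'$ is
determined by its \emph{leading term}, the coefficient of $u_a$ in the image of
$u_b$. This holds even if the values are formal infinite sums of homogeneous
vectors, because $V(a)$ has no singular vector of positive degree. For
$\Phi=\sum_m\Phi_m\otimes v_m$ and $e=\langle h_i,\ep_m\rangle$, the
intertwining property reads $\Phi_mK_i=q^eK_i\Phi_m$ and
\begin{equation}\label{int}
\begin{split}
\Phi_mE_i&=q^{-e/2}E_i\Phi_m+\delta_{m,i}K_i^{1/2}\Phi_{i+1},\\
\Phi_mF_i&=q^{-e/2}F_i\Phi_m+\delta_{m,i+1}K_i^{1/2}\Phi_i .
\end{split}
\end{equation}

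The identities in the next lemma are known for matrix elements
\cite{DFJMN,Ko}, and the link between vertex operators and the Fock space
appears in \cite{KMS}. We need the Hilbert space statement.

\begin{lemma}\label{one}
For each $j$ there is a unitary intertwiner
$\Phi:V(\La_j)\to V(\La_{j-1})\otimes V$ whose leading term is a positive
multiple of $v_j$. It satisfies
\begin{equation}\label{inv}
\sum_m\Phi_m\,q^{2D}\,\Phi_m^*=q^{2D}.
\end{equation}
The vectors obtained from $u_{\La_0}$ by repeatedly applying homogeneous
components of the $\Phi_m$ span $\bigoplus_jV(\La_j)$.
\end{lemma}

\begin{proof}
Let $\mathrm{pr}$ be the orthogonal projection of $\mathcal F_{j-1}$ onto
$V(\La_{j-1})$. It commutes with $U$. Put
\[
w=\sum_{m\ge0}w_m\otimes v_{j-m},\qquad w_m=(-q)^m\,\mathrm{pr}\,|1^m\rangle .
\]
Let $m\ge1$, and let $d_m$ be $1$ if $n$ divides $m$ and $0$ otherwise. The only
$E_i$ which does not kill $|1^m\rangle$ is the one with $i=j-m$. For this $i$,
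\[
E_iw_m=-q^{1+d_m/2}w_{m-1}=-q^{1/2}K_i^{1/2}w_{m-1}.
\]
This says that $w$ is a singular vector of weight $\La_j$.

We have $\|w_m\|\le q^m$. A partition of $m$ has $O(\sqrt m)$ addable and
removable nodes, so the generators have norm $e^{O(\sqrt m)}$ in degree $m$. Thus
every vector of $Uw$ has exponentially decaying components. So $Uw$ is a unitary
highest weight module, and is therefore isomorphic to $V(\La_j)$. Sending
$u_{\La_j}$ to $w/\|w\|$ defines an isometric intertwiner $\Phi$.

The projection $\Phi\Phi^*$ is a bounded intertwiner of
$V(\La_{j-1})\otimes V$. The subspace $u_{\La_{j-1}}\otimes V$ is stable under
the $E_i$ and generates the module under the $F_i$. Hence a bounded intertwiner
is determined by its compression to this subspace. The compression is diagonal,
by weights. It commutes with $E_i$ and $F_i$ for $i\ne j-1$, and these connect
all the $v_m$. So $\Phi\Phi^*$ is a scalar, and $\Phi$ is unitary.

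Let $V^\vee$ have a basis $v_m^\vee$ of weights $-\ep_m$, with
$E_iv_i^\vee=-v_{i+1}^\vee$ and $F_iv_{i+1}^\vee=-v_i^\vee$. Take adjoints in
\eqref{int} and conjugate by $q^D$. The result says that
$\Phi^\vee=\sum_mq^D\Phi_m^*q^{-D}\otimes v_m^\vee$ is a formal intertwiner
$V(\La_{j-1})\to V(\La_j)\otimes V^\vee$. The automorphism
$E_i\mapsto-E_{-i}$, $F_i\mapsto-F_{-i}$, $K_i\mapsto K_{-i}$ carries $V$ to
$V^\vee$. So an isometric intertwiner exists between these modules, and
$\Phi^\vee$ is a multiple of it. This gives \eqref{inv} up to a constant. The
constant is $1$, as one sees by taking traces, since $\chi_{\La_j}$ does not
depend on $j$.

Finally, the terms $w_0$ and $w_1$ show that the span in the statement contains
$u_{\La_j}$ and $F_ju_{\La_j}$ for all $j$. In particular it contains every
$F_iu_{\La_0}$. By \eqref{int} it is then stable under the $F_i$, so it is the
whole space.
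\end{proof}

Now let $a\to b=a+\ep_j$ at any level, and put $\xi=a-\La_{j-1}$. Restrict
$1\otimes\Phi$ to the top component $V(b)$ of $V(\xi)\otimes V(\La_j)$, and
project onto $V(a)\otimes V$. This gives a non-zero bounded intertwiner. A
bounded intertwiner $V(b)\to V(b')$ is a scalar, and is zero if $b\neq b'$.
After normalising we therefore have isometric intertwiners
\[
\Phi_{ab}:V(b)\longrightarrow V(a)\otimes V
\]
with positive leading terms. For fixed $a$ their ranges are orthogonal. For
$|\zeta|=1$, the operator $\Phi_{ab}(\zeta)=\zeta^D\Phi_{ab}\zeta^{-D}$ is an
isometric intertwiner into $V(a)\otimes V_\zeta$.

\section{Half transfer matrices}

Put $\zeta=\zeta_2/\zeta_1$ and $y=\zeta^n$. The intertwiner
$\Rc(\zeta):V_{\zeta_1}\otimes V_{\zeta_2}\to V_{\zeta_2}\otimes V_{\zeta_1}$
which fixes each $v_i\otimes v_i$ is given, for $i\ne j$, by
\[
\Rc(\zeta)\,v_i\otimes v_j=
\frac{q(y-1)\,v_j\otimes v_i+(1-q^2)\zeta^k\,v_i\otimes v_j}{y-q^2}.
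\]
It satisfies $\Rc(1)=1$ and $\Rc(1/\zeta)=\Rc(\zeta)^{-1}$, and it is unitary
for $|\zeta|=1$.

In the next two statements the level $\ell=1$ is allowed. Fix a path
$a\to b\to c$ with steps $\ep_i,\ep_j$. For $i\ne j$ we use the basis
$(v_i\otimes v_j,\ v_j\otimes v_i)$. We write $P$ for the flip, and put
$\Omega=\mathrm{diag}(1,q^{2s}p^{-k/n})$.

The following is the quantum Knizhnik--Zamolodchikov equation for two-point
functions, in the principal gradation. The function $\varphi$ accounts for the
scalar factor
\[
\frac{\varphi(y)}{\varphi(y/p)}=
\frac{(q^2y;r)_\infty(rq^{-2}y;r)_\infty}{(y;r)_\infty(ry;r)_\infty}
\]
of the universal $R$-matrix on $V\otimes V$.

\begin{theorem}[\cite{FR}, see also \cite{DJO}]\label{qKZ}
Up to a positive constant, the leading term of
$\Phi_{ab}(\zeta_1)\Phi_{bc}(\zeta_2)$ is $\varphi(y)\,v_i\otimes v_i$ if $i=j$,
and $\varphi(y)\psi(\zeta)$ if $i\ne j$. Here $\psi$ is the unique solution of
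\[
\psi(\zeta)=q\,\Omega P\Rc(p^{1/n}\zeta)\,\psi(p^{1/n}\zeta)
\]
of the form $\psi_1(y)\,v_i\otimes v_j+\zeta^k\psi_2(y)\,v_j\otimes v_i$, with
power series $\psi_1,\psi_2$ and $\psi_1(0)=1$.
\end{theorem}

The connection matrix of this equation is also known \cite{FR,DJO}. We derive
it because its exact normalisation and its signs matter here.

\begin{proposition}\label{conn}
Let $|\zeta_1|=|\zeta_2|=1$ and $\zeta=q^{2u/n}$, with $u$ imaginary. Then
\[
\Rc(\zeta)\,\Phi_{ab}(\zeta_1)\Phi_{bc}(\zeta_2)
=\frac{\varphi(y)}{\varphi(1/y)}\sum_dC_{bd}\,\Phi_{ad}(\zeta_2)\Phi_{dc}(\zeta_1),
\]
where $C_{bd}$ is $W(a,b,c,d)/[1-u]$ multiplied by $1$, by $y^{k/n-(s+1)/L}$ or
by $-y^{-1/L}$, in the three cases of \eqref{W} respectively.
\end{proposition}

\begin{proof}
It is enough to compare leading terms. The case $i=j$ is immediate. For
$i\ne j$, the asserted diagonal coefficient is
\begin{equation}\label{diag}
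C_{bb}=\zeta^{k-n}\frac{\Theta(q^{2s}y)\,\Theta(q^2)}{\Theta(q^{2s})\,\Theta(q^2/y)} .
\end{equation}
If $s=1$ then $k=1$, and substitution shows that
\begin{equation}\label{s1}
\psi(\zeta)=\frac{(pq^2y;p)_\infty}{(pq^{-2}y;p)_\infty}\,
(v_i\otimes v_j-q\zeta\,v_j\otimes v_i).
\end{equation}
The operator $\Rc(\zeta)$ sends the vector in brackets to
$\frac{1-q^2y}{y-q^2}(\zeta\,v_i\otimes v_j-q\,v_j\otimes v_i)$. This gives
\eqref{diag}, with no other term.

Suppose $2\le s\le L-2$. The functions $\psi$ of the two paths are the columns
of the convergent product
\[
\Pi(\zeta)=\prod_{m=1}^\infty\Omega^m\,qP\Rc(p^{m/n}\zeta)\,\Omega^{-m},
\]
with $m$ increasing from left to right. The matrix
$(pq^{-2}y;p)_\infty\Pi(\zeta)$ is entire, and
$\det\Pi=(pq^2y;p)_\infty/(pq^{-2}y;p)_\infty$. Put
$C^0(\zeta)=\Pi(1/\zeta)^{-1}\Rc(\zeta)\Pi(\zeta)$. Then $\Theta(q^2/y)C^0$ is
holomorphic for $\zeta\ne0$, and $C^0(1)=1$. The difference equation gives
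\[
C^0(p^{1/n}\zeta)=q^{-2}(\det\Omega)^{-1}\,\Omega\,C^0(\zeta)\,\Omega .
\]
The entries $\zeta^{-k}C^0_{11}$ and $C^0_{21}$ are functions of $y$. A function
$h$ holomorphic for $y\ne0$ with $h(py)=-h(y)/(ty)$ is a multiple of
$\Theta(ty)$. It follows that $C^0_{11}$ is given by \eqref{diag}, and that
$C^0_{21}=\gamma\,y^{-1}\Theta(y)/\Theta(q^2/y)$ with $\gamma$ real. So for
$d\ne b$ the coefficient $C_{bd}$ is $y^{-1/L}[u]/[1-u]$ times a real constant
with the sign of $\gamma$.

The two composite vertex operators are isometries with orthogonal ranges, and
$\Rc$ is unitary. Therefore $|C_{bb}|^2+|C_{bd}|^2=1$. By the identity
\[
[s]^2[1+u][1-u]-[1]^2[s+u][s-u]=-[u]^2[s+1][s-1],
\]
the constant has modulus $\sqrt{[s-1][s+1]}/[s]$. In particular $\gamma$, which
is continuous in $q$, never vanishes. As $q\to0$ we have $\Pi=1+O(q^3)$ on the
unit circle, so $\gamma=-q+O(q^3)$. Hence $\gamma<0$ for all $q$.
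\end{proof}

At level one there is a single path, with $s=1$ and $p=rq^2$. The product of
$\varphi(y)$ and the scalar in \eqref{s1} is then
$(rq^2y;r)_\infty/(ry;r)_\infty$. So
\begin{equation}\label{lev1}
\Rc(\zeta)\Phi(\zeta_1)\Phi(\zeta_2)=
\zeta^{1-n}\frac{(q^2y;r)_\infty(r/y;r)_\infty}{(q^2/y;r)_\infty(ry;r)_\infty}\,
\Phi(\zeta_2)\Phi(\zeta_1).
\end{equation}

We return to $\ell\ge2$ and fix $\xi\in P_{\ell-1}$. Each $a\in P_\ell$ has the
class of $\xi+\eta$ for exactly one $\eta\in P_1$. Let $H_a$ be the completion of
the corresponding space in \eqref{dec}. As in \cite{JMOh}, we define bounded
operators $X_{ab}:H_b\to H_a$, for $a\to b$, by
\begin{equation}\label{defX}
1\otimes\Phi=\sum_{a\to b}\pm\,X_{ab}\otimes\Phi_{ab}.
\end{equation}
This is possible because a bounded intertwiner $V(b)\to V(a)\otimes V$ is a
multiple of $\Phi_{ab}$ if $a\to b$, and is zero otherwise. For $b=a+\ep_i$ with
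$1\le i\le n$, we take the sign to be $(-1)^{\sum_{1\le m<i}(a,\ep_m-\ep_i)}$.
The product of these signs around a face with $b\ne d$ is $-1$.

Let $\rho$ be the sum of the $\La_i$. On $H_a$ put
\[
\Delta_a=\frac{|a-\ell\rho/n|^2}{2L},\qquad \D=D-n\Delta_a,\qquad
\omega_a=\chi_a(q^2)\,q^{2n\Delta_a}.
\]
The operator $q^{t\D}$ is of trace class for every $t>0$. For complex $t$, define
$X_{ab}(t)=q^{t\D}X_{ab}\,q^{-t\D}$, at first through its matrix elements.

\begin{proposition}\label{ops}
The spaces $H_a$ are non-zero, and the following hold.
\begin{enumerate}
\item[\rm(i)] $\sum_aX_{ab}^*X_{ab}=1$ and $X_{ab}X_{a'b}^*=\delta_{aa'}$.
\item[\rm(ii)] $\sum_b\omega_bX_{ab}\,q^{2\D}X_{ab}^*=\omega_a\,q^{2\D}$.
\item[\rm(iii)] $X_{ab}(t)$ is uniformly bounded for $-1\le\re t\le0$. For
$-1\le t\le-\tau$,
\[
X_{ad}(t+\tau)X_{dc}(t)=\sum_b\widehat W(a,b,c,d)\,X_{ab}(t)X_{bc}(t+\tau).
\]
\item[\rm(iv)] If bounded operators $Y_a$ on $H_a$ satisfy
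$Y_aX_{ab}=X_{ab}Y_b$ whenever $a\to b$, then they all equal the same scalar.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The map $1\otimes\Phi$ is unitary, and the $\Phi_{ab}$ with fixed $a$ are
isometries with orthogonal ranges. Hence
$(X_{ab})_a:H_b\to\bigoplus_{a\to b}H_a$ is unitary. Since $H_{\xi+\La_0}\ne0$
and the graph is strongly connected, every $H_a$ is non-zero.

(ii) Apply \eqref{inv} to $1\otimes\Phi$. Take the diagonal block
$H_a\otimes V(a)$, and then the partial trace over $V(a)$. As $\Phi_{ab}$ is an
isometry, it contributes $\chi_b(q^2)$. This gives
$\sum_b\chi_b(q^2)X_{ab}q^{2D}X_{ab}^*=\chi_a(q^2)q^{2D}$, which is (ii).

(iii) By (i) and (ii), $X_{ab}(t)$ is bounded on the lines $\re t=0$ and
$\re t=-1$. The three lines theorem, applied to matrix elements, bounds it in
between.

Take $\zeta_1=q^{t_1}$ and $\zeta_2=q^{t_2}$ on the unit circle. Insert
\eqref{defX} into \eqref{lev1} and use Proposition~\ref{conn}. The composites
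$\Phi_{ad}(\zeta_2)\Phi_{dc}(\zeta_1)$ are linearly independent, so we may compare
their coefficients. The signs in \eqref{defX} remove the minus sign of
Proposition~\ref{conn}.

Replacing $D$ by $\D$ multiplies $C_{bb}$ by
$y^{2\Delta_b-\Delta_a-\Delta_c}$. From $(\ep_i,\ep_j)=\delta_{ij}-1/n$, this
exponent is $(1-n)/nL$ if $i=j$, and $s/L-k/n+1/nL$ otherwise. Similarly
$C_{bd}$ with $d\ne b$ is multiplied by $y^{1/nL}$. In all three cases the total
power of $y$ becomes $y^{(1-n)/nL}$. Dividing by the scalar in \eqref{lev1}
produces exactly $1/\kappa$. So
\[
X_{ad}(t_2)X_{dc}(t_1)=\sum_b\widehat W(a,b,c,d)\,X_{ab}(t_1)X_{bc}(t_2),
\qquad u=n(t_2-t_1)/2 .
\]
Fix $t_2=0$. Both sides are weakly continuous on $0\le\re u\le1$ and holomorphic
inside, so the identity persists there. Conjugating by a real power of $q^\D$
gives (iii).

(iv) Let $\mathcal B$ be the algebra of bounded families $Y=(Y_a)$, and put
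\begin{equation}\label{E}
\mathcal E(Y)_b=\sum_aX_{ab}^*Y_aX_{ab},\qquad
\langle Y\rangle=Z^{-1}\sum_a\omega_a\Tr(q^{2\D}Y_a),
\end{equation}
where $Z$ is chosen so that $\langle1\rangle=1$. By (i), $\mathcal E$ is a unital
$*$-endomorphism, and the families in (iv) form its fixed algebra $\mathcal N$.
By (ii), $\mathcal E$ preserves the faithful normal state $\langle\cdot\rangle$.
A weak$^*$ cluster point of the Ces\`aro means of its powers is therefore a
conditional expectation onto $\mathcal N$ which preserves the state.

By Takesaki's theorem \cite{T}, the range of such an expectation is stable under
the modular group of the state. Here that group is conjugation by the imaginary
powers of $q^{D}$. So the homogeneous components of an element of $\mathcal N$
lie in $\mathcal N$.

Let $Y\in\mathcal N$ have degree zero. The operator
$\widehat Y=\bigoplus_aY_a\otimes1$ on $\bigoplus_\eta V(\xi)\otimes V(\eta)$
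commutes with $U$, with $D$ and with each $1\otimes\Phi_m$. So it commutes with
the homogeneous components of $1\otimes\Phi_m$. It acts on
$u_\xi\otimes u_{\La_0}$ by a scalar. By Lemma~\ref{one} it acts by that scalar on
every $u_\xi\otimes V(\eta)$, and these subspaces generate everything under $U$.

If $Y\in\mathcal N$ has non-zero degree, then $Y^*Y$ and $YY^*$ are scalars. One
of $Y$ and $Y^*$ kills the vectors of lowest degree, so $Y=0$.
\end{proof}

\section{Gibbs measures of RSOS models}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $n\ge2$, $\ell\ge2$, $0<q<1$ and $0<u\le1$, with $u<1$ if $n=2$.
\begin{enumerate}
\item[\rm(i)] $\log Z_{M,N}=MN\log\kappa(u)+O(M+N)$.
\item[\rm(ii)] For each $\xi\in P_{\ell-1}$ and $\eta\in P_1$ there is a Gibbs
measure $\nu_{\xi\eta}$ under which the height at the origin has the distribution
$P_{\xi\eta}$ of \eqref{LHP}.
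\item[\rm(iii)] Translation by $(x_1,x_2)$ carries $\nu_{\xi,\La_j}$ to
$\nu_{\xi,\La_{j+x_1+x_2}}$. Each $\nu_{\xi\eta}$ is ergodic under translation by
$(n,0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\xi$. For a sequence of heights $\alpha=(\alpha_0\to\dots\to\alpha_m)$, write
\[
X_\alpha(t)=X_{\alpha_0\alpha_1}(t)\cdots X_{\alpha_{m-1}\alpha_m}(t),\qquad
X_\alpha=X_\alpha(0).
\]
We sum over sequences of a given length. By Proposition~\ref{ops}(i),
\begin{equation}\label{cuntz}
\sum_\alpha X_\alpha^*X_\alpha=1,\qquad
X_\alpha X_\beta^*=\delta_{\alpha\beta}\quad\text{if }\alpha_m=\beta_m .
\end{equation}
The letter $C$ denotes constants depending only on $n,\ell,q,u$.

\medskip\noindent\emph{Step 1: consistent weights.}
Take two lattice paths from a site $o$ to a site $o'$, with steps to the right
and upwards, one lying weakly below the other. Let $\sigma$ be a configuration on
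the region that they enclose, the paths included. Let $\widehat w(\sigma)$ be the
product of $\widehat W$ over its faces.

Let $A$ be the ordered product, along the lower path, of $X(-1)$ for each
horizontal step and $X(\tau-1)$ for each vertical step. Let $A'$ be the product,
along the upper path, of $X(0)$ for each horizontal step and $X(-\tau)$ for each
vertical step. Both are bounded. Following the trace formula of \cite{FJMMN}, put
\begin{equation}\label{nu}
\nu(\sigma)=Z^{-1}\,\widehat w(\sigma)\,\omega_{\sigma(o')}\,
\Tr\bigl(q^\D A'^*\,q^\D A\bigr).
\end{equation}

Suppose that one of the paths turns around a corner of a face of the region. By
Proposition~\ref{ops}(iii), summing over the height at that corner gives the
expression \eqref{nu} for the region with this face removed. Next, parts (i) and
(ii) of that proposition give, for $-1\le t\le0$,
\[
\sum_aX_{ab}(-1-t)^*q^\D X_{ab}(t)=q^\D,\qquad
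\sum_b\omega_bX_{ab}(t)\,q^\D X_{ab}(-1-t)^*=\omega_aq^\D .
\]
So if the two paths share their first or last edge, summing over the height at $o$
or $o'$ removes that edge.

These moves reduce a rectangle to any rectangle inside it. Hence \eqref{nu}
defines a translation invariant linear functional $\nu$ on functions of finitely
many heights. For a single site,
\begin{equation}\label{onept}
\nu(a)=Z^{-1}\chi_a(q^2)\,b^a_{\xi\eta}(q^2),\qquad
Z=n\,\chi_\xi(q^2)\chi_{\La_0}(q^2).
\end{equation}
In particular $\nu(1)=1$. What has to be proved is that $\nu$ is positive.

\medskip\noindent\emph{Step 2: the row transfer matrix is bounded.}
Let $T(\alpha,\beta)$ be the product of $\widehat W$ over a row of $M$ faces with
bottom $\alpha$ and top $\beta$. Applying Proposition~\ref{ops}(iii) $M$ times,
\[
X_\alpha X_{\alpha_M\beta_M}(-\tau)=
\sum_\beta T(\alpha,\beta)\,X_{\alpha_0\beta_0}(-\tau)X_\beta ,
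\]
where $\beta_M$ is fixed in the sum. By \eqref{cuntz},
\[
X_\alpha\,X_{\alpha_M\beta_M}(-\tau)\,X_\beta^*=T(\alpha,\beta)\,X_{\alpha_0\beta_0}(-\tau).
\]
Fix the four corner heights, and view both sides as block matrices indexed by
$\alpha$ and $\beta$. By \eqref{cuntz}, the left side has norm at most
$\|X_{\alpha_M\beta_M}(-\tau)\|$. The right side is the tensor product of a block
of $T$ with $X_{\alpha_0\beta_0}(-\tau)$, which is non-zero by
Proposition~\ref{ops}(i). There are finitely many choices of corners, so
\begin{equation}\label{Tbound}
\|T\|\le C\qquad\text{for all }M.
\end{equation}

This gives $Z_{M,N}\,\kappa^{-MN}\le C^{M+N}$. On the other hand, \eqref{nu}
shows that $|\nu(\sigma)|\le C^{M+N}\widehat w(\sigma)$ on the rectangle. Since
$\nu(1)=1$, we get $Z_{M,N}\,\kappa^{-MN}\ge C^{-M-N}$. This proves (i).

\medskip\noindent\emph{Step 3: $\nu$ is a finite measure on each strip.}
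Consider a rectangle of height $N\ge1$, with bottom $\alpha$, top $\beta$, left
column $c$ and right column $c'$. The trace in \eqref{nu} is
\begin{equation}\label{rect}
\Tr\bigl(q^\D X_\beta^*\,X_c(-\tau)^*\,X_\alpha q^\D\,X_{c'}(\tau-1)\bigr).
\end{equation}
Let $\phi(\alpha)$ be the Hilbert--Schmidt norm of $X_\alpha q^\D$. Then
\eqref{rect} has modulus at most $C^N\phi(\alpha)\phi(\beta)$. By \eqref{cuntz},
$\sum_\alpha\phi(\alpha)^2=\sum_a\Tr_{H_a}q^{2\D}$, which does not depend on the
length $M$. By \eqref{Tbound}, after enlarging $C$,
\[
\sum_\sigma|\nu(\sigma)|\le C^N\langle\phi,T^N\phi\rangle\le C^{3N},
\]
uniformly in $M$. So $\nu$ extends to a finite complex measure on the
configurations of the strip $\Z\times[0,N]$.

\medskip\noindent\emph{Step 4: ergodicity.}
Let $f$ and $g$ depend on finitely many heights in this strip, and let $g_k$ be
$g$ moved $k$ steps to the right. We claim that
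\begin{equation}\label{erg}
\lim_{K\to\infty}\frac1K\sum_{k<K}\nu(fg_k)=\nu(f)\,\nu(g).
\end{equation}
Choose a rectangle of height $N$ containing the support of $f$. For each right
column $c'$, put
\[
O_f(c')=\sum_\sigma f(\sigma)\,\widehat w(\sigma)\,X_\beta^*X_c(-\tau)^*X_\alpha ,
\]
summed over the configurations with that right column. Put
\[
B_f=\sum_{c'}q^{(1-\tau)\D}\,O_f(c')\,q^{\tau\D}X_{c'} .
\]
This belongs to the Hilbert space $\mathcal H$ of families $B=(B_a)$ of
Hilbert--Schmidt operators on the $H_a$. From \eqref{cuntz} and \eqref{rect},
\begin{equation}\label{Bf}
B_fX_{c'}^*=q^{(1-\tau)\D}O_f(c')\,q^{\tau\D},\qquad
\nu(f)=Z^{-1}\sum_a\omega_a\Tr_{H_a}(q^\D B_f).
\end{equation}
For $f=1$ and a rectangle consisting of one column, $B_f=q^\D$.

Now lengthen the rectangle by one column on the right. The new bottom edge enters
$B_f$ through $X_{aa'}q^{\tau\D}=q^{\tau\D}X_{aa'}(-\tau)$.
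Proposition~\ref{ops}(iii) moves this factor past the new column, and absorbs the
weights of the new faces. The effect is to replace $B_f$ by $\mathcal SB_f$, where
\[
(\mathcal SB)_{b'}=\sum_bX_{bb'}(\tau-1)^*\,B_b\,X_{bb'}(-\tau).
\]

Next attach, on the right, a rectangle containing the support of a translate of
$g$. By \eqref{rect} and \eqref{Bf}, the value of $\nu$ on the product of the two
functions is $\lambda_g(B_f)$, where
\[
\lambda_g(B)=Z^{-1}\sum_\sigma g(\sigma)\widehat w(\sigma)\,\omega_{\sigma(o')}
\Tr\bigl(q^{\tau\D}X_\beta(\tau-1)^*BX_c^*X_\alpha(-\tau)\,q^{(1-\tau)\D}X_{c'}(\tau-1)\bigr).
\]
Here $\sigma$ runs over the configurations of the attached rectangle. The
functional $\lambda_g$ is continuous on $\mathcal H$, and
$\lambda_g(q^\D)=\nu(g)$. For a suitable $k_0$ and all $k\ge k_0$ we thus have
\begin{equation}\label{corr}
\nu(fg_k)=\lambda_g(\mathcal S^{k-k_0}B_f).
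\end{equation}

The powers of $\mathcal S$ are uniformly bounded. To see this, consider
\[
B\longmapsto\sum_\alpha X_\alpha(\bar t-1)^*\,B\,X_\alpha(-t),\qquad 0\le\re t\le1,
\]
where $\alpha$ has $k$ steps. This map is holomorphic in $t$, and equals
$\mathcal S^k$ at $t=\tau$. On $\re t=0$ the terms are orthogonal, by
\eqref{cuntz}. The squared norm of the sum is therefore
$\sum_\alpha\|X_\alpha(\bar t-1)^*B\|^2$. Iterating Proposition~\ref{ops}(ii)
gives
\[
\sum_{\alpha:\ \alpha_0=a}\omega_{\alpha_k}X_\alpha(-1)X_\alpha(-1)^*=\omega_a ,
\]
so the squared norm is at most $C\|B\|^2$. The same argument, with left and right
exchanged, applies on $\re t=1$. The three lines theorem gives
$\|\mathcal S^k\|\le C$.

For $Y\in\mathcal B$ put $\iota Y=q^{(1-\tau)\D}Yq^{\tau\D}$. These elements are
dense in $\mathcal H$, and $\mathcal S\iota=\iota\mathcal E$. Every weak$^*$
cluster point of the Ces\`aro means of $\mathcal E^k(Y)$ is fixed by
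$\mathcal E$. By Proposition~\ref{ops}(iv) it is a scalar, and this scalar is
$\langle Y\rangle$. So, for $B=\iota Y$, the Ces\`aro means of $\mathcal S^kB$
converge weakly to
\[
\Bigl(Z^{-1}\sum_a\omega_a\Tr_{H_a}(q^\D B)\Bigr)\,q^\D .
\]
By density and uniform boundedness, the same holds for every $B\in\mathcal H$.
Together with \eqref{Bf} and \eqref{corr}, this proves \eqref{erg}.

\medskip\noindent\emph{Step 5: positivity.}
The total variation $|\nu|$ on the strip is a finite positive measure, invariant
under horizontal translation. By the mean ergodic theorem, the Ces\`aro means of
$g_k$ converge in $L^2(|\nu|)$ to a function $\bar g$. By \eqref{erg} we have
$\nu(f\bar g)=\nu(f)\nu(g)$ for all local $f$. So $\bar g$ equals the constant
$\nu(g)$ almost everywhere for $|\nu|$. Therefore
\[
|\nu|(g)=|\nu|(\bar g)=\nu(g)\,|\nu|(1).
\]
This shows that $\nu$ is positive on every strip. Hence it is a probability
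measure on the configurations of $\Z^2$, ergodic under translation by $(1,0)$.

On each rectangle, \eqref{nu} is $\widehat w(\sigma)$ times a function of the
boundary heights. So $\nu$ is a Gibbs measure. Let $\nu_{\xi\eta}$ be $\nu$
conditioned on the event that the height at the origin has the class of
$\xi+\eta$. This event has probability $1/n$, and it is determined by the height
at any one site. So $\nu_{\xi\eta}$ is again a Gibbs measure, and \eqref{onept}
gives (ii). Translation by $(1,0)$ permutes the $n$ events cyclically, which gives
(iii).
\end{proof}

As $q\to0$ we have $P_{\xi\eta}(\xi+\eta)\to1$. So $\nu_{\xi\eta}$ tends to the
ground state $(\xi,\eta)$.

\section{Jantzen--Seitz modules and hard hexagons}

Let $JS(n,j)$ consist of the empty partition and of the Jantzen--Seitz partitions
whose good removable node has colour $j$. By \cite{FOW,FLOTW}, these partitions
label the highest weight vectors of $V(\La_j)\otimes V(\La_0)$. The principal
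degree of such a vector is the size of the partition. Theorem~\ref{main} therefore
has the following consequence.

\begin{corollary}\label{JS}
Let $\ell=2$ and $x=q^2$. Under the Gibbs measure $\nu_{\La_j\La_0}$, the origin
has height $a$ with probability
\[
\frac{\chi_a(x)}{\chi_{\La_0}(x)^2}\sum_\lambda x^{|\lambda|},
\]
where the sum is over the $\lambda\in JS(n,j)$ with
$\La_j+\mathrm{wt}(\lambda)=a$.
\end{corollary}

In the hard hexagon model, particles occupy sites of the triangular lattice, no
two of them adjacent, and each particle has weight $z$. We realise this lattice as
$\Z^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. Its three
sublattices are given by $x_1+x_2$ modulo $3$. Put
\[
Q(x)=(x;x)_\infty,\qquad
G=\frac1{(x;x^5)_\infty(x^4;x^5)_\infty},\qquad
H=\frac1{(x^2;x^5)_\infty(x^3;x^5)_\infty}.
\]
The Rogers--Ramanujan continued fraction $x^{1/5}H/G$ increases from $0$ to
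$(\sqrt5-1)/2$ on $(0,1)$. So $z=x^{-1}(G/H)^5$ is an analytic bijection from
$0<x<1$ to $z>z_c=(11+5\sqrt5)/2$. The formulas in the next theorem are those
found by Baxter \cite{B1,B2}.

\begin{theorem}\label{hh}
Consider the hard hexagon model at any activity $z=x^{-1}(G/H)^5>z_c$.
\begin{enumerate}
\item[\rm(i)] The partition function per site is
\[
\kappa_{\rm hex}=x^{-1/3}\,\frac{G^4\,Q(x)^2\,Q(x^5)}{H\,Q(x^3)^3}.
\]
\item[\rm(ii)] There are three distinct Gibbs measures, translates of one another,
each ergodic under the translations which preserve the sublattices. In each of
them one sublattice has density $\rho_1$ and the other two have density $\rho_2$,
with
\[
\rho_1-\rho_2=\frac{Q(x)\,Q(x^5)}{Q(x^3)^2}>0 .
\]
\item[\rm(iii)] The free energy is analytic for $z>z_c$ and is not analytic at
$z_c$. As $z$ decreases to $z_c$, the difference $\rho_1-\rho_2$ is asymptotic to
a constant times $(z-z_c)^{1/9}$.
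\end{enumerate}
\end{theorem}

\begin{proof}
Take $n=3$, $\ell=2$, $u=1$ and $x=q^2$. Then $L=5$, $[3]=[2]$ and $[4]=[1]$. Each
class contains two heights. One has the form $2\La_i$ and we call it occupied. The
other is called empty. Any two heights of consecutive classes are joined by an
arrow, unless both are occupied.

The weight \eqref{W} vanishes when $a$ and $c$ are both occupied. An empty face has
$s=3$ and weight $[1]^2/[2]$. Put $g=[2]/[1]$. Relative to the empty face, an
occupied $a$ or $c$ contributes a factor $g^2$, and each occupied $b$ or $d$
contributes $g^{1/2}$. Every site plays each of the four roles once. Once the class
at the origin is fixed, we therefore have the hard hexagon model with activity
$g^5=x^{-1}(G/H)^5$.

(i) Theorem~\ref{main}(i) gives $\kappa_{\rm hex}=\kappa(1)[2]/[1]^2$. Here $p=x^5$
and $r=x^3$, and
\[
\frac{\varphi(1/x)}{\varphi(x)}
=\frac{\{x^4\}\{x^7\}^2\{x^8\}}{\{x^5\}\{x^6\}^2\{x^9\}}
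=\frac{(x^4;x^3)_\infty\,(x;x^3)_\infty^2\,G^2}{Q(x^5)} .
\]
So $\kappa(1)=x^{-8/15}G^2Q(x)^2Q(x^5)/Q(x^3)^3$. Also
$[1]^2/[2]=x^{-1/5}H/G^2$, and (i) follows.

(ii) Use the three measures $\nu_{\La_0\eta}$. The principally specialised
characters are $\chi_{\La_i}=Q(x^3)/Q(x)$ and $\chi_{2\La_i}=H\chi_{\La_i}$. By
\eqref{LHP},
\begin{equation}\label{dens}
\rho_1=\frac{H\,Q(x)}{Q(x^3)}\,b^{2\La_0}_{\La_0\La_0}(x),\qquad
\rho_2=\frac{H\,Q(x)}{Q(x^3)}\,b^{2\La_2}_{\La_0\La_1}(x).
\end{equation}
The case $\eta=\La_2$ also gives $\rho_2$, by the symmetry $i\mapsto-i$.

These branching functions are those of the three-state Potts coset \cite{KW}. The
first is the sum of the Virasoro characters of central charge $4/5$ and weights $0$
and $3$, and the second is the character of weight $2/3$. Each is taken in the form
$\Tr x^{3L_0}$. The alternating formula for these characters and the Jacobi triple
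product give
\[
Q(x^3)\bigl(b^{2\La_0}_{\La_0\La_0}-b^{2\La_2}_{\La_0\La_1}\bigr)
=\sum_{k\in\Z}(-1)^kx^{k(5k+1)/2}=\frac{Q(x^5)}{H}.
\]
This yields the formula for $\rho_1-\rho_2$. Since it is positive, the three
measures are distinct.

(iii) Analyticity for $z>z_c$ is clear from (i). Put $x=e^{-\varepsilon}$ and
$t=e^{-4\pi^2/5\varepsilon}$, and apply the modular transformations of $G$, $H$ and
$Q$, as in \cite[Chapter 14]{B2}. One finds that $z-z_c$ is an analytic function of
$t$ with a simple zero at $t=0$. The function
$\log\kappa_{\rm hex}+3\log Q(t^{5/3})$ is analytic at $t=0$, and $\rho_1-\rho_2$
is asymptotic to a constant times $t^{1/9}$. So $\log\kappa_{\rm hex}$ contains a
non-zero term of order $(z-z_c)^{5/3}$.
\end{proof}

\begin{example}
By \cite{FLOTW}, the series $b^{2\La_2}_{\La_0\La_1}$ enumerates the
Jantzen--Seitz partitions for $n=3$ with $3$-core $(2)$. The first of these are
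$(2)$, $(5)$, $(8)$ and $(3^21^2)$. By \eqref{dens}, the density of hexagons on a
minority sublattice is
\[
\rho_2=\frac{H\,Q(x)}{Q(x^3)}\,(x^2+x^5+2x^8+\cdots)=z^{-2}+9z^{-3}+\cdots .
\]
So the number of irreducible modules of $H_m(\sqrt[3]{1})$ in the blocks with core
$(2)$ which stay irreducible under restriction determines this density exactly, at
every $z>z_c$.
\end{example}

\section{Discussion}

The configuration sums of the $\sln$ RSOS models, and with them the generating
series of Jantzen--Seitz modules, are now known to give one-point functions of
Gibbs measures at all temperatures of the ordered regime. Formula \eqref{nu} gives
all the other correlation functions of these measures.

Two questions remain open. First, we have not proved that every periodic Gibbs
measure is a mixture of the $\nu_{\xi\eta}$. Nor have we proved that
$\nu_{\xi\eta}$ is the limit of finite systems with the ground state $(\xi,\eta)$
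imposed on the boundary, which is how the local height probabilities are introduced
in \cite{ABF}. The free energy in Theorems~\ref{main} and~\ref{hh} does not depend
on these points.

Second, the fluid phase of hard hexagons is not covered, since it does not come from
unitary $U_q(\sln)$-modules with $q$ real. Section~5 uses only the four properties
in Proposition~\ref{ops}, together with the fact that $q^{t\D}$ is of trace class.
Operators with these properties would extend the proof to that phase.

\end{document}
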